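\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]

\def\E{\mathop{\hbox{\sf E}}\nolimits}
\def\P{\mathop{\hbox{\sf P}}\nolimits}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\bS{{\mathbf S}}
\def\cL{{\cal L}}
\def\cF{{\cal F}}
\def\sD{{\sf D}}
\def\sU{{\sf U}}
\def\eps{\varepsilon}
\def\proof{\par\noindent{\bf Proof.\ }}
\def\proofof#1{\par\noindent{\bf Proof of #1.\ }}
\def\eop{\hfill$\square$\vskip 3mm}

\begin{document}

\title{Scaling limit of noncritical Ising quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We apply Krikun's layer decomposition \cite{Kr} to random quadrangulations
weighted by the Ising partition function. We prove that at every noncritical
temperature, high or low, these maps converge after rescaling by $n^{-1/4}$ to
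the Brownian sphere. Along the way we obtain a law of large numbers for
distances in bipartite Boltzmann maps whose faces carry independent shortcuts.
\end{abstract}

\section{Introduction}

Fix $\nu>1$. Put a spin $+$ or $-$ on each face of a rooted planar
quadrangulation, and give weight $\nu^{-1}$ to each edge that separates opposite
spins. Let $Q_n$ be a quadrangulation with $n$ faces, chosen with probability
proportional to the total weight of its spin configurations. This is the model
of Kazakov \cite{Ka}, which has a phase transition at $\nu=4$.

For a map $M$, write $aM$ for its vertex set with the graph distance multiplied
by $a$ and the uniform probability measure. Let $\bS$ be the Brownian sphere
\cite{LG,Mi}.

\begin{theorem}\label{T1}
For every $\nu>1$, $\nu\ne4$, there is a constant $C_\nu\in(0,\infty)$ such that
\[ C_\nu\, n^{-1/4}\, Q_n \to \bS \]
in distribution for the Gromov--Hausdorff--Prokhorov topology.
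\end{theorem}

\begin{corollary}\label{C1}
The same holds when the spins are put on the vertices, with weight $\lambda$ per
monochromatic edge, for every $\lambda>0$ other than $5/3$ and $3/5$.
\end{corollary}

The spins destroy the independence between layers on which the method of
\cite{Kr} rests. We restore it on a large submap of $Q_n$, which turns out to be
an ordinary Boltzmann map. The rest of $Q_n$ sits inside the faces of this
submap and creates shortcuts, and these are handled by the next theorem.

Let $q=(q_k)$ be a regular critical weight sequence (see
Section~\ref{sec.enum}) with $q_1,q_2>0$, and let $M_m$ be a $q$-Boltzmann
bipartite map with $m$ edges. Join every two corners of each face by a
\emph{chord} of random length at least $1$. We assume that the arrays of lengths
in different faces are independent, with a rotation invariant law that depends
only on the degree. Denote by $d$ the graph distance, and by $\delta$ the
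distance that uses both edges and chords.

\begin{theorem}\label{T2}
There is a constant $\kappa\in(0,1]$ such that, in probability,
\[ m^{-1/4}\max_{v,w\in M_m} |\delta(v,w)-\kappa\, d(v,w)| \to 0. \]
\end{theorem}

Theorem~\ref{T2} is proved in Section~\ref{sec.bp} and Theorem~\ref{T1} in
Section~\ref{sec.conv}. The computations are postponed to
Section~\ref{sec.p}, and earlier work is discussed in Section~\ref{sec.disc}.
Our argument uses the symmetry between the two spins, so it leaves the
following question open.

\begin{conjecture}
In a nonzero magnetic field the conclusion of Theorem~\ref{T1} holds for all
$\nu>1$, including $\nu=4$.
\end{conjecture}

Below $c,C$ are positive constants that may change from line to line. A quantity
is \emph{negligible} in $j$ if it is $O(j^{-p})$ for every $p$.

\section{Some facts on Ising quadrangulations}

\subsection{Definitions}

Attach to every edge an independent coin, equal to $1$ with probability
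$1-\nu^{-2}$. An edge is \emph{open} if its coin is $1$ and both its sides have
spin $-$. All other edges are \emph{closed}. An open edge then has weight
$1-\nu^{-2}$, and a closed edge with $j$ minus sides has weight $\nu^{-j}$. The
last weight is a product over the two sides, so faces do not interact across
closed edges.

A \emph{gasket} is a connected component of the graph formed by the closed
edges. It is a bipartite planar map. A \emph{cluster} is a class of quadrangles
connected through open edges. Gaskets and clusters are called \emph{blocks}. The
clusters are the regions into which the closed edges cut the sphere, so the
incidences between gaskets and clusters form a tree. An edge of this tree is a
face of a gasket, and we call it a \emph{neck}.

The \emph{flipped} configuration has the same coins and opposite spins. It has
the same law. No edge of a minus face is open in the flipped configuration, so
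\begin{equation}\label{eq.flip}
\mbox{a cluster of two or more quadrangles lies in one flipped gasket.}
\end{equation}

Give weight $t$ to each quadrangle. Let $W_k(t)$ be the total weight of
\emph{discs}, that is, of configurations on maps whose root face has degree $2k$
and spin $+$ and whose other faces are quadrangles.

A \emph{filling} is a configuration on a quadrangulation of a rooted simple
$2k$-gon, with at least one quadrangle, in which the boundary edges are closed
and every inner edge touching the boundary is open. Let $q_k(t)$ be the total
weight of fillings, where only the inner side of a boundary edge is counted. A
disc is the same thing as its root gasket together with one filling in each
non-root face.

\subsection{Some enumeration results}\label{sec.enum}

For a sequence $q$, let $W^{(l)}$ be the total weight of bipartite maps with
root face of degree $2l$, where each other face of degree $2k$ has weight $q_k$.
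We have just seen that $W_l(t)=W^{(l)}$ for $q=q(t)$. The following facts are
classical, see \cite{Cu,BBG}. Put
\[ \varphi(r)=r-\sum_{k\ge1}q_k\binom{2k-1}{k}r^k. \]
If $W^{(1)}<\infty$, the equation $\varphi(r)=1$ has a smallest positive root $g$,
and
\begin{equation}\label{eq.int}
 W^{(l)}=\binom{2l}{l}\int_0^g r^l\varphi'(r)\,dr .
\end{equation}
In particular $W^{(l+1)}\le 4g\,W^{(l)}$, and $W^{(l)}$ has growth rate $4g$. The
numbers
\[ \pi_0=1/g,\qquad \pi_k=q_k\binom{2k-1}{k}g^{k-1} \]
form a probability distribution. The sequence $q$ is \emph{regular critical} if
$\pi$ has mean one, i.e.\ $\varphi'(g)=0$, and an exponential tail. Integrating
(\ref{eq.int}) by parts and differentiating in $q_k$, we see that the mean number
of non-root faces of degree $2k$ in a map counted by $W^{(l)}$ is
\begin{equation}\label{eq.faces}
 c_l\,\pi_k/(l+k),
\end{equation}
where $c_l$ does not depend on $k$.

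\begin{lemma}\label{L.enum}
Let $\nu>1$, $\nu\neq4$. There are $t_*>0$ and $x_1>x_2$ such that $q(t_*)$ is
regular critical, $x_2>2\sqrt g$, and for all $k\ge1$, $j\ge0$
\begin{gather*}
 t_*^j[t^j]q_k\le Cx_1^{-2k}(j+1)^{-5/2},\qquad
 t_*^j[t^j]W_k\le Cx_2^{2k}(j+1)^{-5/2},\\
 t_*^j[t^j]W_1\ge c\,(j+1)^{-5/2}.
\end{gather*}
\end{lemma}
This is proved in Section~\ref{sec.p}. It is the only place where the condition
$\nu\ne4$ is used.

We also need one known scaling limit.
\begin{theorem}[Marzouk \cite{Ma}]\label{TM}
Let $M^n$ be uniform among rooted bipartite planar maps with prescribed face
degrees $2k_1,2k_2,\ldots$, depending on $n$. Put
$\sigma_n^2=\sum k_i(k_i-1)$. If $\max k_i=o(\sigma_n)$, then
$(3/(2\sigma_n))^{1/2}M^n\to\bS$ in distribution for the
Gromov--Hausdorff--Prokhorov topology.
\end{theorem}
Conditioning on the degrees, we see that this applies to $M_m$. The measure of
$\bS$ has full support, and $\bS$ is homeomorphic to the sphere \cite{LGP}.

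\subsection{Slices}\label{sec.slices}

Until the end of Section~\ref{sec.bp} we work in the setting of
Theorem~\ref{T2}. We recall the slice decomposition of Bouttier and Guitter
\cite{BG,Bo}, written in terms of words.

Start from one letter $\sD$. Each letter $\sD$, independently, becomes final with
probability $\pi_0$. With probability $\pi_k$ it is replaced by a uniform word
with $k$ letters $\sD$ and $k-1$ letters $\sU$. The letters $\sD$ are the
\emph{nodes} of a critical Galton--Watson tree $T$. Read the final word as a
path $h$ from $0$ to $-1$, with $\sU=+1$ and $\sD=-1$. Its points are called
\emph{positions}, and $h$ is their \emph{height}. Each replacement creates a face
whose $2k$ corners are the endpoints of the $2k-1$ new letters. We equip this
face with its chords.

The resulting object is a \emph{slice}. Every node, with its descendants, forms a
slice too. The height of a node, or of its slice, is the height of its first
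position. The \emph{depth} $H$ of a slice is its height minus the smallest height
of its nodes.

Close the path into a cycle with one more $\sU$. Identify positions $i,j$
whenever $h(i)=h(j)$ is the minimum of $h$ on an arc between them. This is a
bijection between slices with $|T|=m+1\ge2$ and bipartite maps with $m$ edges, a
marked edge and a marked vertex $v_*$. It has the following properties.
\begin{itemize}
\item The probability of a map is its weight divided by $g$.
\item Non-root nodes correspond to edges, and leaves correspond to vertices other
 than $v_*$, a leaf giving the vertex at its first position.
\item $d(v,v_*)=h(v)-\min h$. In particular $d(v_0,v_*)=H+1$, where $v_0$ is the
 first position, an end of the marked edge.
\end{itemize}

Let $\P_m$ be the law given $|T|=m+1$, an event of probability of order
$m^{-3/2}$. The number of leaves is exponentially concentrated around $m/g$, so
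$\P_m$ is asymptotically equal in total variation to the law of $M_m$.

A \emph{chain} is a sequence of moves of three kinds: a step to a neighbouring
position, at cost $1$; a \emph{jump} between identified positions, at cost $0$;
and a chord, at the cost of its length. Then $\delta$ is the least cost of a
chain. Using only steps and jumps one can \emph{slide} from $i$ to $j$ at cost
$h(i)+h(j)-2\min_{[i,j]}h$.

\subsection{Basic estimates}

Define a random variable $X$ by $\E f(X)=\E\sum f(h(a))$, the sum being over the
children $a$ of the root. Reversing the word shows that $X$ is symmetric. It has
an exponential tail, and it takes the values $0,\pm1$ because $q_2>0$. The mean
of a sum over the nodes of one generation is an expectation for the random walk
with steps $X$. This is the \emph{many-to-one formula}.

\begin{lemma}\label{L.u}
Let $u(r)=\P\{H\ge r\}$, and let $p(k)$ be the probability that some node has at
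least $k$ children.
\begin{itemize}
\item[\rm(i)] $cr^{-2}\le u(r)\le Cr^{-2}$, and $u(r)-u(r+y)\le Cyr^{-3}$ for
 $1\le y\le r$.
\item[\rm(ii)] $p(k)\le Ce^{-ck}$.
\item[\rm(iii)] $\P\{|T|\le j,\ \max|h|>j^{0.26}\}$ is negligible in $j$.
\end{itemize}
\end{lemma}
\proof
The lower bound in (i) follows from Theorem~\ref{TM} and from
$\P\{|T|\ge j\}\ge cj^{-1/2}$. For the upper bound, apply the union bound to the
children of the root, and treat the word $\sD\sU\sD$ exactly. This gives
\begin{equation}\label{eq.sub}
 u(r)\le \E u(r+X)-\tfrac13\pi_2\,u(r)^2,\qquad r\ge1 .
\end{equation}
Let $f(r)=(1+r^+/r_0)^{-2}$. By Taylor's formula,
$\E f(r+X)-f(r)\le Cr_0^{-2}f(r)^2$ for $r\ge1$. So for large $r_0$ the function
$f$ satisfies the inequality opposite to (\ref{eq.sub}). Then $u-f$, which
vanishes for $r\le0$ and at infinity, cannot have a positive maximum. Hence
$u\le f$.

By (\ref{eq.sub}), $u$ is subharmonic. Start the walk at $r$ and stop it when it
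leaves $(r/2,r+y)$. It leaves downwards with probability at most $Cy/r$, and it
lands below $r/4$ with negligible probability. The last bound in (i) follows by
optional stopping.

For (ii), use $p(k)\le\P\{|T|>j\}+j\,\pi[k,\infty)$ with $j=e^{ck}$. For (iii),
$T$ has more than $y$ generations with $\P_m$-probability at most
$Ce^{-cy^2/m}$ \cite{ADJ}. So only the first $j^{0.51}$ generations matter, and
for these we use the many-to-one formula and Bernstein's inequality.
\eop

\begin{lemma}\label{L.lip}
There is $C_0\ge1$ such that, with $\P_m$-probability tending to one,
$d\le C_0\delta+C_0\log m$ for all pairs of vertices.
\end{lemma}
\proof
Open the root edge into a face of degree two, and take the map with law
proportional to its weight in $W^{(1)}$. We explore it by lazy peeling
\cite{Bu,Cu}. When an edge on a hole of perimeter $2l$ is peeled, a new face of
degree $2k$ appears with probability
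\[ q_kW^{(l+k-1)}/W^{(l)}\le q_k(4g)^{k-1}\le Ce^{-ck}. \]
The edge is glued to a given adjacent edge of the hole with probability
$W^{(l-1)}/W^{(l)}\ge1/(4g)$. To reveal all faces around a vertex, we peel next
to it until it leaves the holes. By these two bounds, the total degree of the
faces found in this way has a bounded exponential moment, conditionally on the
past.

A sequence $(a_1,b_1,\ldots,a_j,b_j)$ of nonnegative integers defines a route
from the root corner: turn $a_1$ corners around the vertex, move $b_1$ corners
along the face, and so on. Let $S$ be the total degree of the faces incident to
the first $j$ vertices of the route. Revealing them in order, we get
$\E e^{\theta S}\le C^j$ for some $\theta>0$.

A route to a vertex $v$ with the fewest faces has distinct vertices and distinct
faces. Put $\Sigma=\sum(a_i+b_i)$. Then $\Sigma\le2S$, the $d$-distance from the
root to $v$ is at most $\Sigma$, and the $\delta$-distance is at least $j$. So
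the probability that $d\ge C_0\delta+y$ for some $v$ is at most
\[ \sum_j\ \sum_{\Sigma\ge C_0j+y}C^je^{-\theta\Sigma/2}
   \le\sum_j (C')^je^{-\theta(C_0j+y)/4}\le Ce^{-\theta y/4} \]
if $C_0$ is large. Here the inner sum runs over sequences. Conditioning on $m$,
marking a vertex and moving the root cost only a power of $m$.
\eop

\section{Distances and branching process}\label{sec.bp}

\subsection{Layer decomposition}

A \emph{row} is a path made of slices and letters $\sU$. It may be cyclic or
bi-infinite. Its \emph{top positions} are those not interior to a slice. A chain
in a row may use only the chords of its slices. In a \emph{random row} the
heights of the slices are given, and the slices are independent with the law of
Section~\ref{sec.slices}. The \emph{flat row} is the bi-infinite random row with
all slices at height $0$. Our map is the cyclic row with a single slice.

In a row, take the nodes of height at most $-r$ that have no ancestor with this
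property. Outside their slices every down step starts above $-r$. Erase the
excursions above $-r$ that lie outside these slices. What remains is a new row,
the \emph{layer} $\cL_r$. Every chain in $\cL_r$ is a chain in the original row.

Let $\cF_r$ be generated by everything except the contents of the slices of
$\cL_r$. By the branching property, $\cL_r$ is a random row given $\cF_r$. Thus
the layers, read towards $v_*$, form a branching process with independent
blocks. For quadrangulations this is essentially the skeleton of \cite{Kr}. The
new feature is that a face can cross several layers, so a slice of $\cL_r$ may
start strictly below $-r$.

We shall use three simple properties.
\begin{itemize}
\item Each slice contains on average exactly one slice of $\cL_r$. This follows
 from the many-to-one formula and recurrence.
\item A chain that starts outside the slices of $\cL_r$ cannot enter one before it
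 reaches a height $\le-r$. So the cheapest chain to such a height is
 $\cF_r$-measurable, and it ends at a top position of $\cL_r$.
\item Let $v$ be a top position with $h(v)>-r$, and let $v'$ be the first position
 of the first slice of $\cL_r$ to the right of $v$. Then $h(v')=-r$, and the slide
 from $v$ to $v'$ costs $h(v)+r$.
\end{itemize}
For $R>r$, let $Y_{r,R}(v)$ be the least cost of a chain in $\cL_r$ from $v'$ to
a height $\le-R$. It is at most $R-r$ when $\cL_R$ is not empty. For the flat
row we write simply $Y_{r,R}$, and we put
\[ \kappa=\liminf_{A\to\infty}\ \liminf_{r\to\infty}\ \frac{\E Y_{r,Ar}}{Ar}, \]
where $A$ and $r$ are integers. Finally, let $\P^N$ be the law of the map given
$H\ge N$.

\begin{lemma}\label{L.pinch}
For every $\eps>0$ there is $\eta\in(0,\eps)$ such that for large $N$ the
following holds with $\P^N$-probability at least $1-\eps$.
\begin{itemize}
\item[\rm(a)] All faces have degree at most $\log^2N$, and
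 $d\le C_0\delta+\log^2N$.
\item[\rm(b)] No set of vertices of $d$-diameter at most $\eta N$, at distance at
 least $\eps N$ from $v_0$ and $v_*$, separates $v_0$ from $v_*$.
\end{itemize}
\end{lemma}
\proof
We first check that $|T|/N^4$ is tight in $(0,\infty)$ under $\P^N$. We have
$\P\{|T|>N^4/\theta\}\le C\sqrt\theta N^{-2}$. Next suppose that $\cL_{N/2}$ has
$Z\ge1$ slices, all of height at least $-3N/4$. The height condition fails with
negligible probability. Then
\[ \P\{H\ge N,\ |T|\le\theta N^4\mid\cF_{N/2}\}
 \le\min\big(CZN^{-2},\ \exp(-cZN^{-2}\theta^{-1/2})\big), \]
which tends to $0$ with $\theta$, uniformly in $Z$. Since $u(N/2)\le Cu(N)$,
tightness follows.

Now (a) follows from Lemmas~\ref{L.u} and \ref{L.lip}. If (b) failed for every
$\eta$, then by Theorem~\ref{TM} the space $\bS$ would have a cut point with
positive probability. Indeed, a path of the limit that avoids a point is
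approximated by paths of the map that avoid a neighbourhood of this point. A
sphere has no cut points.
\eop

\subsection{Crossing one layer}

Call a slice \emph{deep} if it contains a slice of $\cL_r$. The part of $\cL_r$
that it contains is its \emph{portion}. A portion is determined by a finite
sequence of slices with their heights, and $\cL_r$ is the concatenation of the
portions. We show that a portion forgets the height at which its slice started.

\begin{lemma}\label{L.forget}
Let $\Lambda_r^y$ be the law of the portion of a slice of height $-y$,
conditioned to be deep. Then $\Lambda_r^y-\Lambda_r^0\to0$ in total variation as
$r\to\infty$, uniformly in $0\le y\le r^{1/10}$.
\end{lemma}
\proof
In a slice of height $0$, stop each branch at its first node of height exactly
$-y$, or at generation $n_0=\lfloor\sqrt r\rfloor$ if this comes first. Let $Z$ be
the number of stopped nodes. It is a conditional expectation of the size of
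generation $n_0$, so $\E Z=1$ and $\E Z^2\le Cn_0$.

By the many-to-one formula, the mean number of stopped nodes of height other than
$-y$ is the probability that the walk avoids $-y$ for $n_0$ steps. This is at most
$C(1+y)n_0^{-1/2}=o(1)$. By the same formula we may assume, up to a negligible
error, that the first $n_0$ generations have heights above $-r/2$.

Each stopped node is then deep with probability at most $u(r/2)$, independently.
The probability that two of them are deep is $o(r^{-2})$, and so is the
probability that one of height other than $-y$ is deep. Hence, uniformly over
sets $F$ of portions,
\[ u(r)\Lambda_r^0(F)=(1-o(1))\,u(r-y)\Lambda_r^y(F)+o(r^{-2}). \]
We conclude by Lemma~\ref{L.u}(i).
\eop

\begin{lemma}\label{L.step}
For all $A\ge2$ and $\eps>0$ there is $L$ such that the following holds for large
$r$, with $R=Ar$. Let $v$ be a top position of a random row. Suppose that the
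$Lr^2$ slices on each side of $v$ are distinct and have heights in
$[-r^{1/10},0]$. Let $\Gamma$ be the least cost of a chain from $v$ to a height
$\le-R$ within this part of the row. Then
\[ \E\min(\Gamma,R)\le r+\E Y_{r,R}+\eps R . \]
\end{lemma}
\proof
We first show that the optimal chain for $Y_{r,R}$ meets a tight number of
portions. The \emph{left side} of a slice consists of the positions where $h$
equals its minimum over the earlier positions. The \emph{right side} is defined
symmetrically. A slice of height $0$ is a \emph{wall} if $H\ge2R$ and every chain
inside it from the left side to the right side, with both ends at heights in
$[-R,-r]$, costs more than $\eta'R$.

When the slice is closed into a map, its two sides become one geodesic from $v_0$
to $v_*$. A chain between the sides, completed by a piece of this geodesic, winds
once around $v_*$. Its vertices therefore separate $v_0$ from $v_*$. Apply
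Lemma~\ref{L.pinch} with $N=2R$ and $\eps=1/(4A)$. It shows that, for small
$\eta'=\eta'(A)$, a slice with $H\ge2R$ is a wall with probability at least
$1/2$. So a deep slice is a wall with probability at least $c(A)$.

The optimal chain costs at most $R$ and stays above $-R$ until its last move. It
cannot jump over a wall, and it crosses fewer than $1/\eta'$ walls. Hence there is
$K$ such that, with probability at least $1-\eps/3$, it stays within $K$ portions
on each side of $v$.

In the row of the statement each slice is deep with probability at least $u(r)$.
For large $L$ there are $K$ deep slices on each side, with probability at least
$1-\eps/3$. Given which slices are deep, their portions are independent. By
Lemma~\ref{L.forget} they can be coupled to agree with those of the flat row with
probability $1-o(1)$. On the intersection of these events $\Gamma\le r+Y_{r,R}$.
\eop

\subsection{Upper bound}

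\begin{lemma}\label{L.up}
Consider the flat row, or a cyclic random row whose slices have heights in
$[-\sqrt R,0]$. Uniformly in the row, the top position $v$ and
$r\in[2\sqrt R,R)$,
\[ \E\big[(Y_{r,R}(v)/R-\kappa)^+;\ \cL_R\ne\emptyset\big]\to0
   \qquad\mbox{as }R\to\infty. \]
\end{lemma}
\proof
Fix $\eps>0$. Choose $A_0>1/\eps$ such that $\E Y_{r_0,R_0}\le(\kappa+\eps)R_0$
for infinitely many $r_0$, where $R_0=A_0r_0$. Take $L$ from Lemma~\ref{L.step}
and then a large such $r_0$. Put $B=Lr_0^2$ and $s_i=iR_0$.

We construct $\cF_{s_i}$-measurable top positions $w_i$ of $\cL_{s_i}$, starting
from $w_0=v$ and stopping if a layer is empty. Suppose that $s_i\ge r$, that
$\cL_{s_i}$ has at least $2B$ slices, and that some chain within $B$ slices of
$w_i$ goes from $w_i$ to a height $\le-s_{i+1}$ at cost at most $R_0$. Then follow
the cheapest such chain. In all other cases slide to the right until the height
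is at most $-s_{i+1}$. Let $w_{i+1}$ be the endpoint. Each stage costs at most
$R_0$, and $Y_{r,R}(v)$ is at most $R_0$ plus the total cost of the stages with
$r\le s_i<R$.

Call such a stage \emph{bad} if a slice of $\cL_{s_i}$ within $B$ slices of $w_i$
has height below $-s_i-r_0^{1/10}$. We claim that each stage is bad with
probability at most $\eps$.

The offending slice is not a slice of the initial row, so it has a parent node.
Let $j\ge1$ be minimal such that this parent belongs to a slice of
$\cL_{s_{i-j}}$. The parent has height above $-s_{i-j+1}$. It therefore has more
than
\[ k_j=(j-1)R_0+r_0^{1/10} \]
children. Say that a slice of $\cL_{s_{i-j}}$ \emph{survives} if it contains a
slice of $\cL_{s_i}$. Each stage passes over at most $B$ whole surviving slices,
and at most $B$ lie between $w_i$ and the offending slice. So the parent belongs
to one of the first $(j+1)(B+1)$ surviving slices on either side of $w_{i-j}$.
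Given $\cF_{s_{i-j}}$, the slices survive independently, each with probability at
least $u(jR_0)$. The probability of a bad stage is thus at most
\[ \sum_{j\ge1}2(j+1)(B+1)\,\frac{p(k_j)}{u(jR_0)}. \]
By Lemma~\ref{L.u} this is less than $\eps$ when $r_0$ is large.

Call a stage \emph{thin} if it is not bad and its layer has fewer than $2B$
slices. At a thin stage, with conditional probability at least $\pi_0^{2B}$, all
slices are single letters and the next layer is empty. So the mean number of thin
stages is at most $\pi_0^{-2B}$.

By Lemma~\ref{L.step}, every other stage has conditional mean cost at most
$(\kappa+3\eps)R_0$. The total cost differs from the sum of the conditional means
by a martingale of variance $O(RR_0)$. The upper limit of the expectation in the
statement is therefore at most $4\eps$.
\eop

Since $|y|=2y^+-y$, Lemma~\ref{L.up} and the definition of $\kappa$ give
\begin{equation}\label{eq.conc}
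 \lim_{A\to\infty}\ \limsup_{r\to\infty}\
 \E\Big|\frac{Y_{r,Ar}}{Ar}-\kappa\Big|=0 .
\end{equation}

\subsection{Lower bound}

Let $\Delta_N$ be the $\delta$-distance in the map from $v_0$ to the set
$\{h\le-N\}$.

\begin{lemma}\label{L.lln}
$\Delta_N/N\to\kappa$ in $\P^N$-probability.
\end{lemma}
\proof
Fix a small $\eps>0$. For $\eps N\le s\le N$ we have $u(s)\le C\eps^{-2}u(N)$. So
an event whose conditional probability given $\cF_s$ is small enough has small
$\P^N$-probability. For the upper bound, slide to the layer of index
$\lceil\eps N\rceil$ and apply Lemma~\ref{L.up} to this layer.

For the lower bound, take $\eta$ from Lemma~\ref{L.pinch} and put
\[ R=\lfloor\eta N/(100C_0)\rfloor,\qquad D=\lfloor\eps R\rfloor,
   \qquad r=\lfloor R/A\rfloor . \]
We shall choose $L$ large, then $\theta$ small, then $A$ large. Let $s$ be one of
the boundedly many multiples of $R$ in $[2\eps N,(1-3\eps)N]$.

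The layer $\cL_s$ has on average one slice under $\P$. So it has at most $LN^2$
slices, except with $\P^N$-probability $C/L$. We condition on $\cF_s$, assuming
this bound and that all slices of $\cL_s$ have height at least $-s-\log^2N$. Cut
$\cL_s$ by at most $2L/\theta$ top positions, the \emph{marks}, into groups of at
most $\theta N^2$ slices. For a mark $v$, let $v'$ be the corresponding position
of $\cL_{s+r}$. We claim that the following two events have probability as close
to one as we wish.
\begin{itemize}
\item[(I)] Each group contains at most one slice of $\cL_{s+r}$ of depth $\ge D$.
\item[(II)] Let $v,z$ be marks. Take any chain in $\cL_{s+r}$ from $v'$ to a
 height $\le-s-R$. If neither this chain nor the slide from $v$ to $v'$ passes
 over $z$, then the chain costs at least $(\kappa-\eps)R$.
\end{itemize}

For (I), let $J$ be the number of such slices in a group of size $w$. Then
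$\E J=w\,u(D)$. If a slice of the group has depth at least $D+2r$ and no node with
$r$ or more children, then $J\ge1$. Hence
\[ \P\{J\ge2\}\le\E J-\P\{J\ge1\}
   \le w\big(u(D)-u(D+2r)+p(r)\big)+(w\,u(D))^2 . \]
The sum over the groups is at most $CLN^2(rD^{-3}+\theta N^2D^{-4})+o(1)$, which
is small for small $\theta$ and large $A$.

For (II), fix $v,z$ and cut the cyclic row at $z$. The number of its deep slices
has bounded mean. By Lemma~\ref{L.forget}, with probability $1-o(1)$ their
portions can be identified with consecutive portions of a flat row, with $v$ at
the origin. The chain then costs at least $Y_{r,Ar}$. We conclude by
(\ref{eq.conc}), since the number of pairs of marks does not depend on $A$.

Now assume (a) and (b), as well as (I) and (II) for every $s$. Take a chain from
$v_0$ to $\{h\le-N\}$ and stop it when it first reaches a height $\le-s-R$. Let
$\gamma$ be its part after the last position that is not interior to a slice of
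$\cL_{s+r}$. Then $\gamma$ is a chain in $\cL_{s+r}$ that starts at a top
position. We show that it costs at least $(\kappa-4\eps)R$, and we may suppose
that it costs at most $R$.

By (I), every top position of $\cL_{s+r}$ is joined to some $v'$ by a slide that
passes over no slice of depth $\ge D$. Such a slide costs at most $3D$. In this
way we extend $\gamma$ to a chain that starts from some $v'$. By (a), the extended
chain stays within $d$-distance $5C_0R$ of $v'$.

The top positions of $\cL_{s+r}$ separate $v_0$ from $v_*$. By (b), one of them is
at distance more than $\eta N/2$ from $v'$. So some mark $z$ is at distance more
than $\eta N/2-4R$ from $v'$. A chain that passes over $z$ while above $-s-R$
visits a position $i$ with $h(i)=\min_{[z,i]}h$, which is within distance $R$ of
$z$. Thus neither the extended chain nor the slide from $v$ to $v'$ passes over
$z$. By (II), $\gamma$ costs at least $(\kappa-\eps)R-3D$.

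The chains $\gamma$ for different $s$ are disjoint. Summing over $s$, we get
$\Delta_N\ge(\kappa-C\eps)N$.
\eop

\subsection{Conditioning on the size}

\proofof{Theorem~\ref{T2}}
Fix $\eps,\theta>0$ and let $N$ be of order $m^{1/4}$. The event
\[ F_N=\{H\ge N,\ |\Delta_N-\kappa N|>\eps N\} \]
belongs to $\cF_N$, and by Lemma~\ref{L.lln} its probability is $o(m^{-1/2})$. A
forest of $Z$ trees has $j$ nodes with probability $(Z/j)\P\{S_j=-Z\}$, where $S$
is the walk that steps by $k-1$ with probability $\pi_k$. By the local limit
theorem this is at most $C/j$, uniformly in $Z$. Hence
\[ \P_m\{F_N,\ \cL_N\mbox{ has at least $\theta m$ nodes}\}
   \le Cm^{3/2}\,\P(F_N)/(\theta m)\to0 . \]

The layer $\cL_N$ contains a leaf for every vertex $v\ne v_*$ with
$d(v,v_*)\le H-N$. On $\{H\ge N+\eps m^{1/4}\}$, Theorem~\ref{TM} shows that there
are at least $\theta m$ of these, up to a probability that vanishes with
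$\theta$. Moreover $H/m^{1/4}$ is tight, and
\[ \Delta_N\le\delta(v_0,v_*)\le\Delta_N+H+1-N. \]
Letting $N$ run over multiples of $\lfloor\eps m^{1/4}\rfloor$, we get
$\delta(v_0,v_*)-\kappa\,d(v_0,v_*)=o(m^{1/4})$ in probability.

Given the map, $v_0$ is an end of a uniform edge and $v_*$ is an independent
uniform vertex. Sample $K$ edges and $K$ vertices. By Theorem~\ref{TM}, both
samples are $\eps m^{1/4}$-dense with probability close to one when $K$ is large.
For edges we use that a set of $j$ vertices meets at least $j/2$ edges. The
function $\delta-\kappa d$ is $2$-Lipschitz for $d$ in each variable, so the
estimate extends to all pairs. Finally $\kappa\ge1/C_0$ by Lemma~\ref{L.lip}.
\eop

\section{Convergence to the Brownian sphere}\label{sec.conv}

From now on $t=t_*$ and $q=q(t_*)$. Let $\Pi$ be the measure on unrooted
configurations on the sphere, each counted with its weight divided by its number
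of automorphisms. Configurations rooted at a closed edge are counted by $W_1-1$.
Given the spins, every edge is closed with probability at least $\nu^{-2}$. So by
Lemma~\ref{L.enum} the configurations with $n$ faces have $\Pi$-mass of order
$n^{-7/2}$. Let $\bP_n$ be the normalized restriction of $\Pi$ to them. Under
$\bP_n$ the underlying map is $Q_n$.

\subsection{The giant gasket}

A neck of length $2k$ has a filling on one side and a disc on the other. By
Lemma~\ref{L.enum}, the $\bP_n$-mean number of such necks whose smaller side has
$j$ quadrangles is at most
\begin{equation}\label{eq.neck}
 C\,(x_2/x_1)^{2k}\,n\,(j+1)^{-5/2}.
\end{equation}
So with probability tending to one
\begin{equation}\label{eq.small}
 \mbox{every neck has length at most $C\log n$ and a side of size at most
 $n^{3/4}$.}
\end{equation}

Call a gasket \emph{giant} if it has at least $n^{0.8}$ edges. Let $G$ be the
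event that a giant gasket exists, and let $G'$ be the same event for the flipped
configuration. Under (\ref{eq.small}) a giant gasket is unique, and each of its
fillings has at most $n^{3/4}$ quadrangles.

\begin{lemma}\label{L.dich}
For every $\eps>0$ there is $\eps'>0$ such that, with probability at least
$1-\eps$, some gasket has at least $\eps'n$ edges or some cluster has at least
$\eps'n$ quadrangles. Consequently $\bP_n(G\cup G')\to1$.
\end{lemma}
\proof
Orient each neck towards its larger side and take a sink of the tree of blocks.
The pieces attached to this block have sizes at most $n/2$. By (\ref{eq.neck}),
those of size at least $J$ have mean total size at most $CnJ^{-1/2}$. So their
total size is at most $n/2$ with probability at least $1-CJ^{-1/2}$. A block with
$m$ edges or $m$ quadrangles has $O(m)$ necks, and therefore $m\ge cn/J$. The last
claim follows from (\ref{eq.flip}).
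\eop

Extend the law $\P$ by giving each node with $k\ge1$ children an independent
filling, chosen with probability proportional to its weight in $q_k$. Let $\xi$ be
the number of quadrangles in the filling, with $\xi=0$ for a leaf. Put
$\mu=\E\xi$, and let $\Xi$ be the sum of $\xi$ over $T$. Lemma~\ref{L.enum} gives
$\P\{\xi>j\}\le Cj^{-3/2}$.

As the length of a chord we take the distance between its ends in the filling.
Then $\delta$ is exactly the graph distance of the whole quadrangulation between
vertices of the gasket.

In each gasket $M$, mark a uniform edge and a uniform vertex. By
Section~\ref{sec.slices}, for any function $f\ge0$ of a marked gasket and its
fillings,
\begin{equation}\label{eq.palm}
 \int\sum_M f(M)\,d\Pi
 =g\,\E\Big[\frac{f}{\#\mbox{edges}\cdot\#\mbox{vertices}};\ |T|\ge2\Big].
\end{equation}
In particular, the $\bP_n$-probability that some gasket with $m$ edges has a
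property $F$ is at most
\begin{equation}\label{eq.transfer}
 Cn^{7/2}\big(m^{-7/2}\,\P_m\{F,\ \Xi=n\}+e^{-cm}\big).
\end{equation}

\begin{lemma}\label{L.giant}
On $G$, the giant gasket has the following properties in probability.
\begin{itemize}
\item[\rm(i)] Its number of edges is $m=n/\mu+O(n^{2/3})$.
\item[\rm(ii)] $\max|\delta-\kappa d|=o(n^{1/4})$.
\item[\rm(iii)] Fix $K$, and let $\psi$ be a function of $K$ nodes with their
 words and fillings, such that $|\psi|\le C\sum(1+k^2+\xi)$. The sum of $\psi$ over
 all windows of $K$ consecutive nodes in depth-first order is $m\E\psi+o(n)$, where
 $\E\psi$ is computed for independent nodes.
\end{itemize}
\end{lemma}
\proof
Under $\P_m$ the nodes in depth-first order are independent variables conditioned
on an event of probability at least $cm^{-3/2}$. By (\ref{eq.transfer}), any event
that is negligible for independent nodes can be ignored. By (\ref{eq.small}) we
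may truncate at $\xi\le n^{3/4}$ and $k\le C\log n$. Bernstein's inequality then
gives $|m\mu-n|\le n^{0.8}$. Applied to each of $K$ classes of disjoint windows, it
also gives (iii).

For the rest we use the faces of degree two, whose fillings do not affect
$\delta$. Two minus quadrangles, glued along two pairs of opposite sides by open
edges, form a tube. One end of the tube can be closed by any disc of perimeter
two. By Lemma~\ref{L.enum},
\[ \P\{\xi=j\mid k=1\}\ge cj^{-5/2},\qquad j\ge2. \]
The characteristic function $\chi$ of this law thus satisfies
$|\chi(\alpha)|\le1-c|\alpha|^{3/2}$ on $[-\pi,\pi]$. By Fourier inversion, a sum
of $cn$ such variables takes any given value with probability at most
$Cn^{-2/3}$. There are at least $cn$ nodes with $k=1$, except with probability
$e^{-cn}$. So for every event $F$ determined by the gasket and by $\delta$,
\begin{equation}\label{eq.smooth}
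 \P_m\{F,\ \Xi=n\}\le Cn^{-2/3}\,\P_m(F)+e^{-cn}.
\end{equation}

Let $y=|m\mu-n|\ge Cn^{2/3}$. By the cycle lemma, $\Xi$ is distributed under
$\P_m$ as the sum of $\xi$ over $m+1$ independent nodes conditioned on
$\sum k=m$. Split these nodes into two halves. By the local limit theorem, each
half has a bounded density with respect to independent nodes. If $\Xi=n$, the sum
over one half deviates from its unconditioned mean by at least $y/3$. By
truncation and Chebyshev's inequality this has probability at most $Cny^{-3/2}$.
Using the faces of degree two of the other half as above, we get
\[ \P_m\{\Xi=n\}\le Cn^{1/3}y^{-3/2}+e^{-cn}. \]
The sum over $An^{2/3}\le y\le n^{0.8}$ is at most $CA^{-1/2}+o(1)$. With
(\ref{eq.transfer}) this proves (i).

Finally, sum (\ref{eq.smooth}) over the $O(An^{2/3})$ remaining values of $m$ and
use Theorem~\ref{T2}. This proves (ii).
\eop

\subsection{Diameter of the fillings}

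At low temperature a filling can contain a large region of the opposite phase.
The bound below therefore uses the gaskets of both the configuration and its
flip.

\begin{lemma}\label{L.diam}
The $\Pi$-mass of configurations with at most $j$ faces and diameter more than
$j^{0.3}$ is negligible in $j$.
\end{lemma}
\proof
By (\ref{eq.palm}) and Lemma~\ref{L.u}(iii), we may assume that every gasket and
every flipped gasket has diameter at most $Cj^{0.26}$. By (\ref{eq.flip}), any two
vertices of a cluster are then within the same distance of each other. It is
enough to show that the tree of blocks has diameter at most $j^{0.01}$.

Root the configuration at a closed edge, so that it becomes a disc, and call this
disc generation $0$. The holes of the clusters adjacent to the root gasket of a
disc contain the discs of the next generation. Given its exterior, each of these
is chosen with probability proportional to its weight in some $W_l$.

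By (\ref{eq.faces}), such a disc has on average at most $c_l\mu/(l+1)$
quadrangles. Its root gasket has on average $c_l\pi_1/(l+1)$ faces of degree two.
Each of these faces contains a quadrangle that is not in the next generation. So
the mean number of quadrangles in generation $i$ is at most
$C(1-\pi_1/\mu)^i$, and the diameter of the tree of blocks has an exponential
tail.
\eop

Consider the fillings of perimeter at most $C\log n$, with at most $n^{3/4}$
quadrangles, that have a vertex at distance more than $n^{0.23}$ from the
boundary. Gluing the boundary of such a filling along a fixed plane tree gives a
configuration of diameter more than $n^{0.23}$. This changes the weight by at
most a power of $n$, and each configuration is obtained at most polynomially many
times. By Lemma~\ref{L.diam} these fillings have negligible total weight. The
discs that can complete them have weight $W_k\le n^{C}$. With (\ref{eq.small}) we
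conclude that on $G$, with probability tending to one,
\begin{equation}\label{eq.near}
 \begin{array}{c}
 \mbox{every vertex in a filling of the giant gasket}\\
 \mbox{is within distance $n^{0.23}$ of the boundary of this filling.}
 \end{array}
\end{equation}

\subsection{Identifying the limit}

Put
\[ C_\nu=\frac1\kappa\Big(\frac{9\mu}{4\sum_kk(k-1)\pi_k}\Big)^{1/4}. \]

\begin{lemma}\label{L.onG}
For every bounded function $f$ that is Lipschitz for the
Gromov--Hausdorff--Prokhorov distance,
\[ \bE_n\big[f(C_\nu n^{-1/4}Q_n);\,G\big]=\bP_n(G)\,\E f(\bS)+o(1). \]
The same holds with $G'$ in place of $G$.
\end{lemma}
\proof
Let $M$ be the giant gasket. We first compare the vertex measures of $M$ and
$Q_n$. Give a leaf the masses $\omega=\iota=1$. Give any other node $\iota=0$, and
let $\omega$ be the number of inner vertices of its filling. Apart from $v_*$,
$\omega$ counts the vertices of $Q_n$ and $\iota$ those of $M$.

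Apply Lemma~\ref{L.giant}(iii) to
\[ \psi=\Big|\sum\big(\omega/\E\omega-\iota/\E\iota\big)\Big|, \]
for which $\E\psi=o(K)$. We can thus cut the depth-first order into intervals of
length $K$ so that the total discrepancy of the two normalized masses over the
intervals is arbitrarily small, if $K$ is large.

The distances in $T$ between consecutive nodes add up to at most $2m$. So all but
$o(n)$ intervals have diameter at most $\log n$ in $T$. A node and its parent are
edges of a common face. By (\ref{eq.small}) and (\ref{eq.near}), the vertices
counted in such an interval form a set of diameter $o(n^{1/4})$. Hence the
Prokhorov distance between the two measures on $n^{-1/4}Q_n$ tends to zero.
Together with Lemma~\ref{L.giant}(ii) and (\ref{eq.near}), this shows that the
distance between $n^{-1/4}Q_n$ and $\kappa n^{-1/4}M$ tends to zero in probability
on $G$.

By (\ref{eq.small}) and Lemma~\ref{L.giant}, the face degrees of $M$ belong, with
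probability tending to one, to a deterministic set ${\cal D}_n$ on which
\[ m\sim n/\mu,\qquad \sigma_n^2\sim m\sum_kk(k-1)\pi_k,\qquad
   \max k_i\le C\log n \]
uniformly. A configuration has a bounded number of gaskets with degrees in
${\cal D}_n$. Up to $o(1)$, the expectation in the statement is therefore
$\bE_n\sum f(\kappa C_\nu n^{-1/4}M)$, where the sum runs over these gaskets.

The total weight of the ways to fill a map with $n$ quadrangles depends only on
its face degrees. So in this sum the map is uniform given its degrees, and
Theorem~\ref{TM} applies. Flipping preserves both $\bP_n$ and $Q_n$, which gives
the statement for $G'$.
\eop

\subsection{The two phases}

We now know the limit on $G$ and on $G'$, but these events may overlap. We show
that asymptotically they either coincide or are disjoint.

Let $\Theta_J$ be the proportion of quadrangles that lie in clusters of size more
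than $J$ \emph{of the flipped configuration}.

\begin{lemma}\label{L.erg}
There are constants $\theta_J$ such that
$\bP_n\{G,\ |\Theta_J-\theta_J|>\eps\}\to0$ for every $\eps>0$.
\end{lemma}
\proof
Give each node an extra independent coin, to be used if its edge has two plus
sides. Lemma~\ref{L.giant}(iii) remains valid. Call a node \emph{small} if its
slice has at most $K$ nodes.

For a quadrangle in the filling of a small node, compute its flipped cluster
inside the slice of its highest small ancestor. Let $\Theta_{J,K}$ be the
proportion of quadrangles for which this cluster has size more than $J$. That
slice is determined by the $K$ nodes on either side in depth-first order. By
Lemma~\ref{L.giant}, $\Theta_{J,K}$ converges to a constant on $G$.

A slice of depth $H$ has $2H+2$ boundary edges. A quadrangle counted in $\Theta_J$
but not in $\Theta_{J,K}$ either belongs to a node that is not small, or lies in a
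set of at most $J$ quadrangles attached to such an edge. So
\[ n\,|\Theta_J-\Theta_{J,K}|\le\sum_{\rm not\ small}\xi
   \ +\ J\sum_{\rm highest\ small}(2H+2). \]
Every highest small node is a child of a node that is not small. By
Lemma~\ref{L.giant}(iii), the right side divided by $m$ is asymptotically at most
\[ \E[\xi;|T|>K]+4JK^{0.3}\E[k;|T|>K]+4J\E[H;\,|T|\le K,\,H>K^{0.3}], \]
where $k$ and $\xi$ refer to the root. As $K\to\infty$, the first term tends to
zero. The second is $O(K^{-0.2}\log K)$, and the third tends to zero by
Lemma~\ref{L.u}(iii).
\eop

\proofof{Theorem~\ref{T1}}
On $G'$, a flipped cluster of size more than $J$ lies in a filling with $\xi>J$ of
the flipped giant gasket. By Lemma~\ref{L.giant},
\[ \Theta_J\le\E[\xi;\xi>J]/\mu+o(1)\quad\mbox{on }G', \]
and this bound tends to zero as $J\to\infty$. Outside $G'$, Lemma~\ref{L.dich}
gives $\Theta_J\ge\eps'$ for every fixed $J$ and large $n$, except with
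probability $\eps$.

If $\inf_J\theta_J>0$, it follows that $\bP_n(G\cap G')\to0$. Since
$\bP_n(G\cup G')\to1$, we add the two statements of Lemma~\ref{L.onG}.

If $\inf_J\theta_J=0$, it follows that $\bP_n(G\setminus G')\to0$. Then
$\bP_n(G')\to1$, and the statement of Lemma~\ref{L.onG} for $G'$ is enough.
\eop

\proofof{Corollary~\ref{C1}}
The case $\lambda=1$ is the theorem of \cite{LG,Mi}. Quadrangulations are
bipartite, so reversing the spins of one vertex class exchanges $\lambda$ and
$1/\lambda$. For $\lambda>1$, Kramers--Wannier duality shows that the partition
function equals that of the face model with $\nu=(\lambda+1)/(\lambda-1)$, up to a
factor that depends only on $n$. The value $\nu=4$ corresponds to $\lambda=5/3$.
\eop

\section{Enumeration}\label{sec.p}

Here we prove Lemma~\ref{L.enum}. Put
\[ b=\frac{\nu}{\nu^2-1},\qquad P(x)=b\nu x-tx^3, \]
\[ W(t,x)=\sum_{k\ge0}W_k(t)\,x^{-2k-1},\qquad
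   \Phi(t,x)=\sum_{k\ge1}q_k(t)\,x^{2k-1}. \]
We start from the known solution of the two-matrix model \cite[Chapter 8]{Ey}. It
states that, as formal series in $t$,
\begin{equation}\label{eq.curve}
 W(t,x(z))=P(x(z))-b\,y(z),\qquad y(z)=x(1/z).
\end{equation}
Here $x(z)=\gamma z+\alpha_1z^{-1}+\alpha_3z^{-3}$, and the coefficients are
determined by the requirement that the right side be $1/(\gamma z)+O(z^{-3})$ at
infinity.

Put $s=3t\gamma^2/b$ and $p=\nu/(1+s)$. The coefficients of $z^3$, $z$ and
$z^{-1}$ give
\[ x(z)=\gamma\Big(z+\frac pz-\frac{s}{3z^3}\Big),\qquad
   t=\frac{b^2}{3}\,s\,\Big(p^2-1+\frac{s^2}{3}\Big), \]
and therefore
\[ \frac{dt}{ds}=\frac{b^2}{3}\,\frac{(1-s)\big(\nu^2-(1+s)^4\big)}{(1+s)^3}. \]
Let $s_*=\min(1,\sqrt\nu-1)$ and $t_*=t(s_*)$. Since $\nu\ne4$, the zero of
$dt/ds$ at $s_*$ is simple. So $s(t)$ is analytic on $[0,t_*)$ and has a square
root singularity at $t_*$.

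By (\ref{eq.curve}), $W_k=-b\,[z^{-1}]\,x^{2k}x'y$ is a polynomial in
$\gamma^2,p,s$. By Pringsheim's theorem the series $W_k(t)$ converges on
$[0,t_*]$. For $k=1$ we find
\begin{equation}\label{eq.W1}
 t^2W_1=\frac{b^3s^2}{9}\Big(p^3\big(1-\tfrac s3\big)+\nu\big(\tfrac{2s}3-1\big)\Big),
 \qquad \frac{d}{dt}(t^2W_1)=\frac{2b\nu}{3}\,\frac{s}{1+s}.
\end{equation}

\medskip\noindent{\bf The branch point.}
We have $x'(z)=\gamma z^{-4}(z^4-pz^2+s)$. For $0<s\le s_*$,
\[ p\ge1+s\ge2\sqrt s, \]
and both inequalities are equalities only if $\nu=4$. So $\zeta^2-p\zeta+s$ has
two distinct positive roots $\zeta_-<\zeta_+$, and $\zeta_+\ge1$. Put
$z_+=\sqrt{\zeta_+}$ and $x_+=x(z_+)>0$. Note that $y'(z_+)=0$ if and only if
$1/\zeta_+$ is a root. This happens exactly when $s=s_*$.

By (\ref{eq.curve}), $W$ is analytic on $(x_+,\infty)$, and for $s<s_*$ it is
singular at $x_+$. So $4g=x_+^2$ for $t<t_*$, and also for $t=t_*$ by monotone
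convergence. At $t_*$ the derivative $\partial_xW$ stays bounded as
$x\downarrow x_+$, because $y'(z_+)=0$. On the other hand, (\ref{eq.int}) gives
\begin{equation}\label{eq.Wint}
 W(t,x)=\int_0^g\frac{\varphi'(r)\,dr}{\sqrt{x^2-4r}},
\end{equation}
whose derivative is bounded only if $\varphi'(g)=0$. Thus $q(t_*)$ is critical.

\medskip\noindent{\bf The face weights.}
Integrating (\ref{eq.Wint}) term by term over $[0,x^2/4]$, we get the usual
relation
\[ W(t,x+i0)+W(t,x-i0)=x-\Phi(t,x),\qquad 0<x<x_+ . \]
Near $z_+$ the equation $x(z)=x$ has two roots $z_1,z_2$. So for $x$ slightly less
than $x_+$,
\begin{equation}\label{eq.Phi}
 \Phi(t,x)=x-2P(x)+b\big(y(z_1)+y(z_2)\big).
\end{equation}
The right side is symmetric in the two roots. It is therefore analytic in $(s,x)$
near $(s_*,x_+(s_*))$. The series $\Phi$ has nonnegative coefficients. By
Pringsheim's theorem, it converges and satisfies (\ref{eq.Phi}) at a fixed point
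$x_1>x_+(s_*)$, for all $t\le t_*$ close to $t_*$. In particular $q(t_*)$ is
regular. Fix $x_2\in(x_+(s_*),x_1)$.

\medskip\noindent{\bf The coefficients.}
At $s=s_*$ we have $dt/ds=0$, hence $\partial_s\gamma=\gamma/(2s)$. A direct
computation then gives
\[ \frac{2s\,\partial_sx}{z\,\partial_zx}=\lambda(z^2),\qquad
   \frac{2s\,\partial_sy}{z\,\partial_zy}=-\lambda(z^{-2}),\qquad
   \lambda(\zeta)=\frac{\zeta^2+p\frac{1-s}{1+s}\zeta-s}{\zeta^2-p\zeta+s}. \]
If $s_*=1$, then $\lambda=(\zeta^2-1)/(\zeta^2-p\zeta+1)$. Otherwise $p=1+s_*$ and
$\lambda=(\zeta+1)/(\zeta-1)$. In both cases $\lambda(\zeta)=-\lambda(1/\zeta)$.
So on every branch the derivative of $y$ in $s$ at fixed $x$ vanishes at $s_*$.

Let $f(t)$ be $\Phi(t,x_1)$ or $W(t,x_2)$. This is an algebraic series with
nonnegative coefficients. It is analytic in $s$ near $s_*$, with zero first
derivative there. Hence
\[ |f''(t)|\le f''(|t|)\le C(t_*-|t|)^{-1/2}. \]
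So at each of the finitely many singularities of $f$ on $|t|=t_*$, the singular
Puiseux exponents are at least $3/2$. Singularity analysis \cite{FS} gives
$t_*^j[t^j]f\le C(j+1)^{-5/2}$. This proves the two upper bounds of
Lemma~\ref{L.enum}.

By (\ref{eq.W1}), the exponent of $W_1$ at $t_*$ is exactly $3/2$. Therefore
\[ j^{5/2}t_*^j[t^j]W_1=c_0+\sum_i c_i\omega_i^j+o(1), \]
with $c_0>0$ and finitely many $\omega_i\ne1$ of modulus one. Averaging, we see
that the left side exceeds $c_0/2$ somewhere in every sufficiently distant
interval of a certain fixed length. Inserting a folded plus quadrangle in the
root face shows that $[t^{j+1}]W_1\ge[t^j]W_1$. So the lower bound holds for all
$j$. \eop

\section{Discussion}\label{sec.disc}

The model was solved by Kazakov \cite{Ka} and by Boulatov and Kazakov \cite{BK},
and bijectively by Bousquet-M\'elou and Schaeffer \cite{BMS}. Away from the
critical point its counting exponent is that of uniform maps, which is why the
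Brownian sphere has been the expected limit.

The closest geometric results concern Ising triangulations. Their local limits
were constructed by Albenque, M\'enard and Schaeffer \cite{AMS} and by Chen and
Turunen \cite{CT}. Albenque and M\'enard \cite{AM} identified the spin cluster of
the root as a Boltzmann map, regular critical at low temperature. This describes
the intrinsic metric of one cluster, but not distances in the whole map. We know
of no published scaling limit for these distances at a noncritical temperature.
For critical Fortuin--Kasteleyn maps, a different family, convergence to
Liouville quantum gravity spheres is the subject of the recent preprint
\cite{OA}.

The layer decomposition is due to Krikun \cite{Kr}. Curien and Le Gall \cite{CLG}
used it to show that local modifications of the distance on triangulations only
multiply the scaling limit by a constant. Their method was extended by
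Leh\'ericy \cite{Le} to quadrangulations and uniform maps, and by Carrance
\cite{Ca} to Eulerian triangulations. The plan of Section~\ref{sec.bp}, from a flat
model to thin annuli, is theirs. The slides used with (I) are a form of Krikun's
linear separating cycle. In those works the layers have an exact product law.
With unbounded face degrees we use Lemmas~\ref{L.forget} and \ref{L.up} in its
place, and Lemma~\ref{L.lip} replaces the deterministic comparison of the two
distances.

Our gaskets are modelled on those of Borot, Bouttier and Guitter \cite{BBG}. The
splitting of the edge weight is of Fortuin--Kasteleyn type, and it amounts to
integrating out one matrix in the two-matrix model. A giant core with
fluctuations of order $n^{2/3}$ appears in \cite{BFSS}. Albenque, Fusy and
Leh\'ericy \cite{AFL} combined such a core with \cite{CLG} to treat cubic planar
graphs.

We say nothing about $\nu=4$, and the constant $\kappa$ is not explicit. We expect
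that $G$ and $G'$ asymptotically coincide for $\nu<4$ and are disjoint for
$\nu>4$, but the proof does not need to decide this. To treat Ising
triangulations in the same way one would need a version of Theorem~\ref{T2} for
maps that are not bipartite.

\end{document}
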